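\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title{Removing Multicolor Sunflowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sets $S_1,\ldots,S_k$ form a sunflower if every element that lies in two of them lies in all of them. Buci\'c, He and Lee recently proved the Erd\H{o}s--Szemer\'edi conjecture that a family of subsets of $[n]$ with no $k$ distinct members forming a sunflower is exponentially smaller than $2^n$. We prove a multicolor removal lemma with polynomial bounds for every number of petals. If $k$ families contain at most an $\eps^C$ proportion of all sunflowers, with one set from each family, then all of these sunflowers can be destroyed by deleting sets of total measure $\eps$. This holds for the $p$-biased measure with $p\le 1/k^2$, and for vectors in $[D]^n$ with $D\ge k^2$, and $C$ does not depend on $n$. We deduce that for every $p$, including the uniform measure, a family of measure $\alpha$ contains an $(\alpha/2)^C$ proportion of the sunflowers of any prescribed petal density. This strengthens the Erd\H{o}s--Szemer\'edi conjecture, and the previous bound was triply exponential. We also show that for $p\le 1/(300k^2)$ the largest product of the measures of $k$ families with no multicolor sunflower is
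$$p^2(1-p)+o(1),$$
which is the sparse analogue of a conjecture of Mubayi and Wang.
\end{abstract}

\section{Introduction}
We use $[n]$ for $\{1,\ldots,n\}$ and $2^{[n]}$ for its power set, and we let $\mu_p(S)=p^{|S|}(1-p)^{n-|S|}$ be the $p$-biased measure on $2^{[n]}$. The integer $k\ge 3$ is fixed. A $k$-tuple of sets $(S_1,\ldots,S_k)$ is a \emph{sunflower} if every element that lies in two of the sets lies in all of them. The intersection of the sets is the \emph{core}, and the rest of $S_j$ is the $j$th \emph{petal}. It is convenient to allow empty petals, and we call a sunflower \emph{proper} if it has none. Similarly, $k$ vectors in $[D]^n$ form a sunflower if in each coordinate their entries are all equal or all distinct.

Sunflowers were introduced by Erd\H{o}s and Rado~\cite{ER60}, whose problem for uniform families is still open; see~\cite{ALWZ}. In 1978, Erd\H{o}s and Szemer\'edi~\cite{ES78} asked for the largest family in $2^{[n]}$ with no sunflower of $k$ distinct sets, and conjectured that its size is at most $c_k^n$ with $c_k<2$. For $k=3$, Alon, Shpilka and Umans~\cite{ASU13} reduced this to the cap set problem, which was solved by Ellenberg and Gijswijt~\cite{EG} with the method of Croot, Lev and Pach~\cite{CLP}. Naslund and Sawin~\cite{NS} gave a direct proof. The general case was settled in 2026, by way of the corresponding problem for vectors.

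\begin{theorem}[Buci\'c, He, Lee~\cite{BHL}]\label{bhl}
If no $k$ distinct members of $\A\subset 2^{[n]}$ form a sunflower, then $|\A|\le 3\left(2-\frac{1}{16k^3}\right)^n$.
\end{theorem}

Mubayi and Wang~\cite{MW} studied the multicolor problem, in which the $j$th set of the sunflower must come from a family $\A_j$. They determined the largest value of $\sum_j|\A_j|$ when there is no proper sunflower of this kind. They also conjectured that the largest value of $\prod_j|\A_j|$ is $(1/8+o(1))2^{kn}$, and proved this for $k=3$ in the journal version of their paper. The extremal example consists of two copies of $\{S:1\in S\}$, one copy of $\{S:1\notin S\}$, and $k-3$ copies of $2^{[n]}$. So Theorem~\ref{bhl} has no multicolor version in terms of size alone.

The right multicolor version of a density theorem is a removal lemma, in the sense of Ruzsa and Szemer\'edi~\cite{RS}. It says that families with few copies of a configuration are close to families with none. Green~\cite{G05} proved such a lemma for solutions of $x+y+z=0$ in abelian groups, with a tower-type bound. After the solution of the cap set problem, Fox and Lov\'asz~\cite{FL17} obtained a polynomial bound in vector spaces over a fixed finite field. This covers sunflowers in $[3]^n$ with three petals. Their proof samples random subspaces, and it does not apply to four or more petals because the sunflower condition is then not linear.

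In product spaces without linear structure, the published bounds are much weaker. Friedgut and Regev~\cite{FR18} proved a removal lemma for disjoint pairs of sets and for powers of graphs, with a tower-type bound. Lifshitz~\cite{L20} treated configurations in which boundedly many elements lie in more than one set. H\k{a}z{\l}a, Holenstein and Mossel~\cite{HHM} proved a general counting theorem for a single family. It implies that a family of measure $\alpha\le 0.99$ contains at least a $1/\exp\exp\exp(\alpha^{-O(1)})$ proportion of all sunflowers, in the sense defined below. H\k{a}z{\l}a~\cite{H20} asked which product spaces have a removal lemma, and which allow polynomial bounds.

In this paper we prove a polynomial removal lemma for sunflowers with any number of petals.

\begin{definition}
A \emph{multicolor sunflower} in $\A_1,\ldots,\A_k$ is a sunflower $(S_1,\ldots,S_k)$ with $S_j\in\A_j$ for all $j$. The families are \emph{sunflower-free} if they contain no multicolor sunflower, proper or not.
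\end{definition}

To count sunflowers, let $0\le\sigma\le p<1$ and $p+(k-1)\sigma\le 1$. Build a random sunflower by placing each element of $[n]$, independently, in the core with probability $p-\sigma$, in each of the $k$ petals with probability $\sigma$, and in none of the sets otherwise. Each of the $k$ sets then has distribution $\mu_p$. We define
$$t_{p,\sigma}(\A_1,\ldots,\A_k):=\mathbb{P}(S_1\in\A_1,\ldots,S_k\in\A_k).$$
Call $\sigma$ \emph{admissible} for $p$ if $0<\sigma<p$ and $p+(k-1)\sigma<1$, so that every sunflower has positive probability. For $\A_j\subset[D]^n$ we define $t_\theta(\A_1,\ldots,\A_k)$ in the same way. Here each coordinate is a uniformly random constant $k$-tuple with probability $\theta$, and a uniformly random $k$-tuple of distinct symbols otherwise.

\section{Main Results}
Our main result is the removal lemma, which we state for sets and for vectors.

\begin{theorem}\label{sets}
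Let $k\ge3$ and $0<\sigma<p\le 1/k^2$. There is a constant $C$ with the following property. For every $n$ and $0<\eps\le 1/2$, if $\A_1,\ldots,\A_k\subset2^{[n]}$ satisfy
$$t_{p,\sigma}(\A_1,\ldots,\A_k)\le\eps^C,$$
then they can be made sunflower-free by deleting sets of total $\mu_p$-measure at most $\eps$.
\end{theorem}

\begin{theorem}\label{vectors}
Let $k\ge3$, $D\ge k^2$ and $0<\theta<1$. There is a constant $C$ with the following property. For every $n$ and $0<\eps\le1/2$, if $\A_1,\ldots,\A_k\subset[D]^n$ satisfy $t_\theta(\A_1,\ldots,\A_k)\le\eps^C$, then they can be made sunflower-free by deleting at most $\eps D^n$ vectors.
\end{theorem}

The hypothesis concerns only sunflowers of one typical shape, while the conclusion destroys sunflowers of every shape. The next theorem holds for all $p$. It shows that the choice of petal density affects the count only polynomially.

\begin{theorem}\label{count}
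Let $k\ge3$ and $0<p<1$. Suppose that $\sigma'$ is admissible for $p$, and that $\sigma$ is admissible or zero. There is a constant $C$ such that for every $n$ and all $\A_1,\ldots,\A_k\subset2^{[n]}$,
$$t_{p,\sigma'}(\A_1,\ldots,\A_k)\ge\left(\tfrac12\,t_{p,\sigma}(\A_1,\ldots,\A_k)\right)^C.$$
In particular, taking $\sigma=0$,
$$t_{p,\sigma'}(\A_1,\ldots,\A_k)\ge\left(\tfrac12\,\mu_p(\A_1\cap\cdots\cap\A_k)\right)^C.$$
\end{theorem}

A random sunflower is improper with probability at most $k(1-\sigma')^n$. So the case $p=1/2$ and $\A_1=\cdots=\A_k$ of Theorem~\ref{count} contains the Erd\H{o}s--Szemer\'edi conjecture, although with a worse constant than in Theorem~\ref{bhl}. For a single family, averaging Theorem~\ref{bhl} already gives a polynomial count for some petal density that depends on the family. Theorem~\ref{count} gives it for each prescribed density.

Our last result concerns products. Let $P_p(n,k)$ be the maximum of $\prod_j\mu_p(\A_j)$ over families with no proper multicolor sunflower. The example from the introduction gives $P_p(n,k)\ge p^2(1-p)$, and the conjecture of Mubayi and Wang says that this is asymptotically sharp for $p=1/2$.

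\begin{theorem}\label{product}
Let $k\ge3$ and $0<p\le1/(300k^2)$. There is a constant $c>0$ such that
$$P_p(n,k)=p^2(1-p)+O(e^{-cn}).$$
\end{theorem}

We do not prove Theorem~\ref{sets} or Theorem~\ref{product} for the uniform measure. We expect that the restriction on $p$ in the removal lemma is unnecessary.

\begin{conjecture}\label{conj}
Theorem~\ref{sets} holds for every $0<p<1$ and every admissible $\sigma$.
\end{conjecture}

The proof of the removal lemma has three steps. Families that are far from sunflower-free contain a large fractional matching of sunflowers, but these sunflowers may be very atypical. First, a dimension count in a small random cube shows that a constant fraction of the coordinates of such a sunflower can be resampled, with polynomial probability of staying in the families. Second, hypercontractivity turns this into a gain in the number of sunflowers. Third, linear programming duality lets us repeat the gain with errors that form a geometric series, so that nothing depends on $n$. The next five subsections contain the proofs.

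\subsection{Cubes}
Let $m\ge1$ and $Q=\{0,1,\ldots,k\}^m$. Put
$$\gamma=\frac1{2(k+1)},\qquad a=\frac1{2k^2(k+1)^2},\qquad r=\left\lfloor\frac{(1-\gamma)m}{k}\right\rfloor.$$
For $x,y\in Q$, let $d(x,y)\in\{0,1\}^m$ be the indicator vector of the coordinates where $x$ and $y$ differ. Given $H\subset Q$, call $x\in H$ \emph{ordinary} in $H$ if there is a polynomial $P\in\mathbb{F}_2[z_1,\ldots,z_m]$ of degree at most $r$ such that $P(0)=1$, and every $z\in\{0,1\}^m$ with $P(z)=1$ equals $d(x,y)$ for some $y\in H$. The other points of $H$ are \emph{exceptional}.

The next lemma is a dimension count in the style of~\cite{CLP,EG,NS}. The proof of Theorem~\ref{bhl} also uses a linear dependency through a reference point. The feature we need is that the lemma concerns one set and one point at a time.

\begin{lemma}\label{cube}
Every $H\subset Q$ has at most $e^{-am}|Q|$ exceptional points.
\end{lemma}
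\begin{proof}
Let $V$ be the space spanned by the functions $Q\to\mathbb{F}_2$ that depend on at most $m-r-1$ coordinates. It is spanned by the indicators of the events ``$y_i=c_i$ for all $i\in U$'', where $|U|\le m-r-1$ and all $c_i\ne0$. Since $r+1>\frac m{k+1}+\frac m{2k(k+1)}$, Hoeffding's inequality gives
$$\dim V\le\sum_{u=0}^{m-r-1}\binom mu k^u=|Q|\cdot\mathbb{P}\left(\mathrm{Bin}\left(m,\tfrac1{k+1}\right)\ge r+1\right)\le e^{-am}|Q|.$$
Regard each $y\in H$ as the linear functional $g\mapsto g(y)$ on $V$. At most $\dim V$ points of $H$ lie outside the span of the other points of $H$, because such points are linearly independent. We show that every remaining point $x$ is ordinary.

There is a set $G\subset H$ containing $x$ such that $\sum_{y\in G}g(y)=0$ for all $g\in V$. Define
$$P(z)=|\{y\in G:d(x,y)=z\}| \pmod 2,$$
and write $P$ as a multilinear polynomial. Clearly $P(0)=1$, and $P$ is supported on vectors of the form $d(x,y)$ with $y\in H$. By M\"obius inversion, the coefficient of $\prod_{i\in U}z_i$ is the sum of $P(z)$ over all $z$ supported in $U$. This is the parity of the number of $y\in G$ that agree with $x$ outside $U$. If $|U|>r$, then the indicator of agreeing with $x$ outside $U$ belongs to $V$, so the coefficient is zero.
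\end{proof}

\begin{lemma}\label{common}
Suppose that $0$ is ordinary in each of $H_1,\ldots,H_k\subset Q$. Then there are $y_j\in H_j$, $j\in[k]$, with the same support, and this support has size at least $\gamma m$.
\end{lemma}
\begin{proof}
Let $P_j$ be the polynomial for $H_j$ and let $P=P_1\cdots P_k$. Then $P(0)=1$ and $P$ has degree at most $(1-\gamma)m$. Write $P$ as a multilinear polynomial in $1-z_1,\ldots,1-z_m$, and let $U$ be the index set of one of its monomials of least degree. Let $z$ be zero on $U$ and one elsewhere. Then $P(z)=1$, so $P_j(z)=1$ for every $j$, and $z$ has at least $\gamma m$ ones.
\end{proof}

\subsection{Resampling}
We now work in a more general setting. Let $\Omega$ be a finite set, and let $\nu$ be a probability distribution on $\Omega^k$ whose $k$ marginals all equal $\mu$.

\begin{definition}
The distribution $\nu$ is \emph{flexible} if there is a random $k\times k$ array $(Y_{j,s})$ with entries in $\Omega$ such that

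(i) each row $(Y_{j,1},\ldots,Y_{j,k})$ consists of $k$ independent samples from $\mu$, and

(ii) for all $s_1,\ldots,s_k\in[k]$, the tuple $(Y_{1,s_1},\ldots,Y_{k,s_k})$ has distribution $\nu$.
\end{definition}

Fix a flexible $\nu$ and let $R$ be its support. In this subsection and the next, all constants depend only on $\nu$. We identify $(\Omega^k)^n$ with $(\Omega^n)^k$. A \emph{box} is a set $\A=\A_1\times\cdots\times\A_k$ with $\A_j\subset\Omega^n$, and its \emph{edges} are the elements of $\A\cap R^n$. A \emph{fractional matching} in $\A$ is a nonnegative measure $\pi$ on the edges whose $k$ marginals are all bounded pointwise by $\mu^n$. Its total mass is denoted by $|\pi|$, and $|\pi|\le1$. Our goal is the following theorem.

\begin{theorem}\label{general}
There is a constant $C\ge1$ such that for every $n$, if a box $\A$ has a fractional matching of mass $\eps$, then $\nu^n(\A)\ge(\eps/2)^C$.
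\end{theorem}

For $0\le\rho\le1$, let $N_\rho$ be the Markov operator on $R^n$ that treats the $n$ coordinates independently, keeping each with probability $\rho$ and otherwise replacing it by a fresh sample from $\nu$. We write $\pi N_\rho$ for the image of a measure $\pi$. The next proof averages over a random substructure of small dimension, as in the arguments of Varnavides~\cite{V59} and of Fox and Lov\'asz~\cite{FL17}. Here each of the $k$ families gets its own cube, which passes through its own member of the matching.

\begin{lemma}\label{resample}
There is a constant $C_1$ such that if $\pi$ is a fractional matching of mass $\eps>0$ in a box $\B$, then
$$(\pi N_\rho)(\B)\ge(\eps/2)^{C_1}\qquad\hbox{for some }\rho\le1-\gamma.$$
\end{lemma}
\begin{proof}
Let $m=\lceil a^{-1}\ln(2k/\eps)\rceil$. Choose the following objects independently: an edge $X=(X_1,\ldots,X_k)$ with distribution $\pi/\eps$, a uniformly random function $b:[n]\to[m]$, and copies $Y^1,\ldots,Y^n$ of the array. Add a column to each array by letting $Y^i_{j,0}$ be the $i$th coordinate of $X_j$. Define $\Phi_j:Q\to\Omega^n$ and $H_j\subset Q$ by
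$$\Phi_j(y)_i=Y^i_{j,\,y_{b(i)}},\qquad H_j=\Phi_j^{-1}(\B_j).$$
Since $\Phi_j(0)=X_j$, we have $0\in H_j$.

Fix $j$, and let $E_j$ be the event that $0$ belongs to $H_j$ and is exceptional there. It depends only on $X_j$, on $b$, and on the $j$th rows of the arrays. Suppose for a moment that $X_j$ had distribution $\mu^n$. By (i), the variables $Y^i_{j,s}$ with $i\in[n]$ and $0\le s\le k$ would then be independent and identically distributed, and independent of $b$. So the distribution of $H_j$ would be invariant under the translations of $Q=\mathbb{Z}_{k+1}^m$. The probability of $E_j$ would be the expected proportion of $Q$ that is exceptional in $H_j$, which is at most $e^{-am}$ by Lemma~\ref{cube}. The true distribution of $X_j$ is at most $\mu^n/\eps$ pointwise, so
$$\mathbb{P}(E_j)\le\frac{e^{-am}}{\eps}\le\frac1{2k}.$$

Thus, with probability at least $1/2$, Lemma~\ref{common} applies to $H_1,\ldots,H_k$. There are at most $(k+1)^{km}$ choices for the tuple that it produces. Hence there are fixed $y_1,\ldots,y_k\in Q$, with a common support $T$ of size at least $\gamma m$, such that
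$$\mathbb{P}\big((\Phi_1(y_1),\ldots,\Phi_k(y_k))\in\B\big)\ge\tfrac12(k+1)^{-km}.$$
The $i$th coordinate of $(\Phi_1(y_1),\ldots,\Phi_k(y_k))$ equals the $i$th coordinate of $X$ if $b(i)\notin T$. If $b(i)\in T$, then by (ii) it is a sample from $\nu$, independent of $X$ and of the other coordinates. So this tuple has distribution $(\pi/\eps)N_\rho$ with $\rho=1-|T|/m$. Therefore $(\pi N_\rho)(\B)\ge\frac\eps2(k+1)^{-km}$, and the lemma follows because $m=O(\ln(2/\eps))$.
\end{proof}

We use the general hypercontractivity theorem~\cite[Chapter 10]{O14}, with norms taken with respect to $\nu^n$. If every point of $R$ has probability at least $\lambda$, and $u>2$, then
$$\|N_\rho f\|_2\le\|f\|_{u/(u-1)}\qquad\hbox{whenever}\quad 0\le\rho\le(u-1)^{-1/2}\lambda^{1/2-1/u}.$$
The bound on $\rho$ tends to $1$ as $u\to2$. Also $\langle f,N_\rho g\rangle=\langle N_{\sqrt\rho}f,N_{\sqrt\rho}g\rangle$. So there is a constant $1<q<2$, independent of $n$, such that
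\begin{equation}\label{hyper}
\langle f,N_\rho g\rangle\le\|f\|_q\|g\|_q\qquad\hbox{for all }\rho\le1-\gamma.
\end{equation}
From now on we fix
$$c=\frac{2-q}{4C_1+3}.$$

If a box has a fractional matching $\pi\le L\nu^n$, then trivially its measure is at least $|\pi|/L$. The next lemma improves this by a power of $L$.

\begin{lemma}\label{gain}
Let $L^c\ge2$. If a box $\B$ has a fractional matching $\pi$ with $\pi\le L\nu^n$ pointwise and $|\pi|\ge L^{-c}$, then $\nu^n(\B)\ge L^{-1+3c}$.
\end{lemma}
\begin{proof}
Let $f$ be the density of $\pi$ with respect to $\nu^n$. Then $0\le f\le L$ and $\|f\|_1\le1$, so $\|f\|_q\le L^{1-1/q}$. By Lemma~\ref{resample} and (\ref{hyper}), for some $\rho\le1-\gamma$,
$$L^{-2cC_1}\le(|\pi|/2)^{C_1}\le(\pi N_\rho)(\B)=\langle f,N_\rho1_\B\rangle\le L^{1-1/q}\,\nu^n(\B)^{1/q}.$$
Since $q<2$, this gives $\nu^n(\B)\ge L^{-(q-1)-4cC_1}=L^{-1+3c}$.
\end{proof}

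\subsection{Removal}
Fix a box $\A$. For $L\ge1$, let $M(L)$ be the largest mass of a fractional matching $\pi$ in $\A$ with $\pi\le L\nu^n$ pointwise. Let $M$ be the largest mass with no such restriction. Then $M(L)=M$ for large $L$, and
\begin{equation}\label{trivial}
M(L)\le L\,\nu^n(\A).
\end{equation}
We show that lowering $L$ by a power loses very little. Put $c'=c/(k+1)$.

\begin{lemma}\label{descent}
If $L^c\ge2$, then $M(L)\le M(L^{1-c})+(k+3^k)L^{-c'}$.
\end{lemma}
\begin{proof}
By linear programming duality, there are nonnegative functions $\varphi_j$ on $\A_j$ and $\psi$ on the edges such that
$$\varphi_1(x_1)+\cdots+\varphi_k(x_k)+\psi(x)\ge1\qquad\hbox{for every edge }x=(x_1,\ldots,x_k)$$
and
\begin{equation}\label{dual}
\sum_{j=1}^k\int\varphi_j\,d\mu^n+L^{1-c}\int\psi\,d\nu^n=M(L^{1-c})\le1.
\end{equation}
We may assume that $\varphi_j\le1$. Let $s=\lceil L^{c'}\rceil$, so that $s\le2L^{c'}<L^{2c}$. Partition each $\A_j$ according to the value of $\ell_j=\lfloor s\varphi_j\rfloor$. This partitions $\A$ into at most $(s+1)^k$ boxes. Call such a box \emph{low} if $\ell_1+\cdots+\ell_k\le s-k-1$ on it.

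Let $\pi$ attain $M(L)$, and let $\B$ be a low box. On the edges of $\B$ we have $\sum_j\varphi_j\le1-1/s$, and so $\psi\ge1/s$. By (\ref{dual}),
$$\nu^n(\B)\le sL^{-1+c}<L^{-1+3c}.$$
The restriction of $\pi$ to $\B$ is a fractional matching in $\B$, so Lemma~\ref{gain} gives $\pi(\B)<L^{-c}$.

On every edge outside the low boxes we have $1\le\sum_j\varphi_j+k/s$. Integrating this against $\pi$, and using the bound on the marginals of $\pi$, we obtain
$$M(L)\le\sum_{j=1}^k\int\varphi_j\,d\mu^n+\frac ks+(s+1)^kL^{-c}.$$
The first term is at most $M(L^{1-c})$ by (\ref{dual}), the second is at most $kL^{-c'}$, and the third is at most $3^kL^{kc'-c}=3^kL^{-c'}$.
\end{proof}

{\bf Proof of Theorem~\ref{general}.} We may assume that $\eps>0$. Let $L^c\ge2$, and put $L_i=L^{(1-c)^{-i}}$ for $i\ge0$. Then $L_i\ge L^{1+ic}\ge2^iL$ and $L_{i+1}^{1-c}=L_i$. Apply Lemma~\ref{descent} to $L_1,L_2,\ldots$ and add the inequalities. Together with (\ref{trivial}), this gives
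$$\eps\le M\le M(L)+(k+3^k)\sum_{i\ge1}(2^iL)^{-c'}\le L\,\nu^n(\A)+C_2L^{-c'}$$
for a constant $C_2\ge1$. Choose $L=(2C_2/\eps)^{1/c'}$, which satisfies $L^c\ge2$. Then
$$\nu^n(\A)\ge\frac\eps2\left(\frac\eps{2C_2}\right)^{1/c'}\ge\left(\frac\eps2\right)^C$$
for a suitable constant $C$, because $\eps/2\le1/2$. \qed

\begin{corollary}\label{cover}
All edges of a box $\A$ can be destroyed by deleting from $\A_1,\ldots,\A_k$ sets of total $\mu^n$-measure at most $2k\,\nu^n(\A)^{1/C}$.
\end{corollary}
\begin{proof}
By duality there are $\varphi_j\ge0$ with $\sum_j\int\varphi_j\,d\mu^n=M$ and $\sum_j\varphi_j(x_j)\ge1$ on every edge. Delete from $\A_j$ the points where $\varphi_j\ge1/k$. This destroys all edges and removes measure at most $kM$. By Theorem~\ref{general}, $M\le2\nu^n(\A)^{1/C}$.
\end{proof}

\subsection{Petal densities}
We now return to sunflowers. Let $\nu_{p,\sigma}$ be the distribution on $\{0,1\}^k$ that gives mass $p-\sigma$ to $(1,\ldots,1)$, mass $\sigma$ to each unit vector, and the remaining mass to $(0,\ldots,0)$. Let $\eta_\theta$ be the distribution on $[D]^k$ of one coordinate of a random sunflower of vectors. Thus $t_{p,\sigma}$ and $t_\theta$ are the measures of a box under $\nu_{p,\sigma}^n$ and $\eta_\theta^n$.

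\begin{lemma}\label{flex}
If $0<p\le1/k^2$, then $\nu_{p,\,p-p^k}$ is flexible. If $D\ge k^2$, then $\eta_{D^{1-k}}$ is flexible.
\end{lemma}
\begin{proof}
Consider a row of $k$ independent $p$-biased bits. It is nonconstant with probability $v=1-(1-p)^k-p^k$, and $p^k+kv\le k^2p\le1$. So we may choose among the following mutually exclusive cases. With probability $p^k$, all entries of the array are one. For each $j$, with probability $v$, the $j$th row is a random row conditioned to be nonconstant and the other rows are zero. Otherwise all entries are zero. Each row has the correct distribution. A tuple with one entry from each row is $(1,\ldots,1)$ with probability $p^k$, is a given unit vector with probability $p-p^k$, and is zero otherwise.

For vectors, with probability $D^{1-k}$ let all entries equal one uniformly random symbol. Otherwise choose for each row, independently, the pattern of equalities among $k$ independent uniform symbols conditioned not to be all equal. These patterns have at most $k^2\le D$ classes in total, and we assign distinct symbols to the classes uniformly at random. Each row has the correct distribution. In the second case, a tuple with one entry from each row is a uniformly random $k$-tuple of distinct symbols.
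\end{proof}

To reach the other petal densities, we apply Theorem~\ref{general} on a random set of coordinates. For distributions $\nu,\nu'$ on $\Omega^k$, write $\nu\preceq\nu'$ if there is a constant $C\ge1$ such that
$$(\nu')^n(\A)\ge\left(\tfrac12\,\nu^n(\A)\right)^C$$
for every $n$ and every box $\A$. This relation is transitive.

\begin{lemma}\label{exchange}
Let $\nu^*$ be flexible. Let $\tau$ be a distribution with the same marginals as $\nu^*$, whose support is contained in that of $\nu^*$. If $0<\lambda<1$ and a distribution $\nu$ satisfies $\nu\ge\lambda\tau$ pointwise, then
$$\nu\preceq\nu+\lambda(\nu^*-\tau).$$
\end{lemma}
\begin{proof}
Write $\nu=\lambda\tau+(1-\lambda)\tau'$, where $\tau'$ is a distribution. Let $I\subset[n]$ contain each coordinate independently with probability $\lambda$, and sample the coordinates outside $I$ from $\tau'$. Fixing these coordinates turns $\A$ into a random box $\A'$ on the coordinate set $I$. The measures of $\A$ under the $n$th powers of $\nu$ and of $\nu+\lambda(\nu^*-\tau)$ are $\mathbb{E}\,\tau^I(\A')$ and $\mathbb{E}\,(\nu^*)^I(\A')$, respectively.

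The restriction of $\tau^I$ to $\A'$ is a fractional matching with respect to $\nu^*$. So Theorem~\ref{general} gives $(\nu^*)^I(\A')\ge(\tau^I(\A')/2)^C$, which is also true when $I$ is empty. Now take expectations and apply Jensen's inequality.
\end{proof}

{\bf Proof of Theorem~\ref{count}.} We must show that $\nu_{p,\sigma}\preceq\nu_{p,\sigma'}$. Let $p_0=1/k^2$ and $\nu^*=\nu_{p_0,\,p_0-p_0^k}$. This distribution is flexible by Lemma~\ref{flex}, and its support consists of all $k+2$ sunflower patterns.

Suppose that $\sigma<\sigma'$, and take $\tau=\nu_{p_0,0}$, which is supported on the two constant patterns. For $s\in[\sigma,\sigma']$, the masses of these patterns under $\nu_{p,s}$ are bounded below by some $\lambda_0>0$. So for $0<\lambda\le\lambda_0$, Lemma~\ref{exchange} gives
$$\nu_{p,s}\preceq\nu_{p,\,s+\lambda(p_0-p_0^k)}.$$
Finitely many such steps lead from $\sigma$ to $\sigma'$.

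Suppose that $\sigma>\sigma'$, and take $\tau=\nu_{p_0,p_0}$, which is supported on the zero vector and the unit vectors. For $s\in[\sigma',\sigma]$, the masses of these patterns under $\nu_{p,s}$ are again bounded below by some $\lambda_0>0$. Lemma~\ref{exchange} gives $\nu_{p,s}\preceq\nu_{p,\,s-\lambda p_0^k}$ for $0<\lambda\le\lambda_0$, and finitely many steps suffice as before. \qed

\bigskip

{\bf Proof of Theorems~\ref{sets} and~\ref{vectors}.} For sets, put $\sigma^*=p-p^k$. Both $\sigma$ and $\sigma^*$ are admissible, so Theorem~\ref{count} gives $t_{p,\sigma^*}\le2t_{p,\sigma}^{1/C'}$ for some constant $C'$. The distribution $\nu_{p,\sigma^*}$ is flexible, and the edges of a box are exactly its multicolor sunflowers. By Corollary~\ref{cover}, they can all be destroyed by deleting measure at most $4k\,t_{p,\sigma}^{1/C''}$ for some constant $C''$. If $t_{p,\sigma}\le\eps^C$ with $\eps\le1/2$ and $C$ large, this is at most $\eps$.

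For vectors, put $\theta^*=D^{1-k}$ and $\nu^*=\eta_{\theta^*}$. Lemma~\ref{exchange} with $\tau=\eta_0$ gives $\eta_s\preceq\eta_{s+\lambda\theta^*}$ for $0<\lambda\le1-s$. With $\tau=\eta_1$ it gives $\eta_s\preceq\eta_{s-\lambda(1-\theta^*)}$ for $0<\lambda\le s$. Hence $\eta_{\theta^*}\preceq\eta_\theta$ for every $0<\theta<1$, and Corollary~\ref{cover} finishes the proof in the same way. \qed

\subsection{Products}
The removal lemma reduces Theorem~\ref{product} to families with no multicolor sunflower at all. For these we prove an exact bound, by fixing one element at a time as in the work of Frankl and R\"odl~\cite{FR87}. We first need an estimate for pairwise disjoint sets, which form a sunflower with empty core.

\begin{lemma}\label{disjoint}
Let $p\le\min\{1/8,\,1/(2k)\}$. If $\F_1,\ldots,\F_k$ are sunflower-free, then for each $i$,
$$\mu_p(\F_i)\le\Big(\sum_{j\ne i}(1-\mu_p(\F_j))\Big)^3.$$
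\end{lemma}
\begin{proof}
Let $\mathcal{U}$ be the family of all sets that contain a member of $\F_i$. The intersection of three independent $\mu_{1/2}$-random sets has distribution $\mu_{1/8}$, and if it lies in $\mathcal U$ then so do all three. Therefore $\mu_p(\F_i)\le\mu_{1/8}(\mathcal U)\le\mu_{1/2}(\mathcal U)^3$. Since $1/2+(k-1)p\le1$, there are pairwise disjoint random sets $S_1,\ldots,S_k$ such that $S_i$ has distribution $\mu_{1/2}$ and the others have distribution $\mu_p$. Whenever $S_i\in\mathcal U$, some $j\ne i$ has $S_j\notin\F_j$. The union bound now gives $\mu_{1/2}(\mathcal U)\le\sum_{j\ne i}(1-\mu_p(\F_j))$.
\end{proof}

\begin{lemma}\label{exact}
Let $0<p\le1/(300k^2)$ and $\beta=p^2(1-p)$. If $\A_1,\ldots,\A_k\subset2^{[n]}$ are sunflower-free, then $\prod_j\mu_p(\A_j)\le\beta$.
\end{lemma}
\begin{proof}
We use induction on $n$. If $n=0$, then one of the families is empty. Let $n\ge1$, put $a_j=\mu_p(\A_j)$, and suppose that $\prod_ja_j>\beta$. Define families on $[n-1]$ by
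$$\A_j^1=\{S\setminus\{n\}:n\in S\in\A_j\},\qquad\A_j^0=\{S\in\A_j:n\notin S\},$$
and let $x_j$ and $y_j$ be their respective measures. Then $a_j=px_j+(1-p)y_j$. The families $\A_1^{e_1},\ldots,\A_k^{e_k}$ are sunflower-free whenever $(e_1,\ldots,e_k)$ is constant or a unit vector. By induction,
\begin{equation}\label{ind}
\prod_jx_j\le\beta,\qquad\prod_jy_j\le\beta,\qquad x_i\prod_{j\ne i}y_j\le\beta\quad\hbox{for all }i.
\end{equation}

\emph{Step 1: two of the families are close to $\{S:n\in S\}$.}
Put $r_j=x_j/a_j\le1/a_j$, and order the families so that $r_1\ge\cdots\ge r_k$. Writing $z^+=\max\{z,0\}$, we have
\begin{equation}\label{ratio}
\frac{y_j}{a_j}=\frac{1-pr_j}{1-p}\ge1-2p(r_j-1)^+.
\end{equation}
If $r_1\le1$, then $y_j\ge a_j$ for all $j$, contrary to (\ref{ind}). So $r_1>1$, and (\ref{ind}) gives
\begin{equation}\label{token}
r_1\prod_{j\ge2}\frac{y_j}{a_j}<1.
\end{equation}
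With $s=(r_2-1)^+$, (\ref{ratio}) and (\ref{token}) imply $(1+s)(1-2kps)<1$. This forces $s>0$ and $r_2=1+s>1/(2kp)$. Consequently
$$\sum_{j\ge3}(r_j-1)^+\le\prod_{j\ge3}\frac1{a_j}<\frac{a_1a_2}\beta\le\frac1{\beta r_1r_2}<5k^2.$$
By (\ref{ratio}), $\prod_{j\ge3}y_j/a_j\ge1-10pk^2\ge1/2$. Now (\ref{token}) gives $1-pr_2<2/r_1$. Since $r_1\ge4$, it follows that $r_1\ge r_2>1/(2p)$, and then that $1-pr_2<4p$. Thus $a_j<px_j/(1-4p)$ for $j=1,2$, and so
$$x_1x_2\prod_{j\ge3}a_j>(1-p)(1-4p)^2\ge1-9p.$$
Define
$$u=(1-x_1)+(1-x_2)+\sum_{j\ge3}(1-y_j).$$
As $a_j\le1-(1-p)(1-y_j)$, the previous inequality gives $e^{-(1-p)u}\ge1-9p$. Hence $u\le10p$.

\emph{Step 2: the remaining parts are small.}
Apply Lemma~\ref{disjoint} to $\A_1^1,\A_2^0,\A_3^0,\ldots,\A_k^0$ and to $\A_1^0,\A_2^1,\A_3^0,\ldots,\A_k^0$. We obtain
\begin{equation}\label{ysmall}
y_1,\,y_2\le u^3\le100p^2u\le pu/10.
\end{equation}
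Reorder the last $k-2$ families so that $x_3$ is the smallest of $x_3,\ldots,x_k$, and put $v=\sum_{j\ge4}(1-x_j)$. We claim that
\begin{equation}\label{xsmall}
x_3\le(u+v)/4.
\end{equation}
Lemma~\ref{disjoint}, applied to $\A_1^1,\ldots,\A_k^1$, gives $x_3\le(u+v)^3$. This proves the claim if $u+v\le1/2$. The claim is also clear if $u+v>1/2$ and $x_3\le1/8$. Finally, if $x_3>1/8$, then every $x_j$ exceeds $1/8$, and so $x_j\ge e^{-3(1-x_j)}$. By (\ref{ind}), $e^{-3(u+v+1)}\le\beta\le2700^{-2}<e^{-15}$. Hence $u+v>4$, and the claim holds again.

\emph{Step 3: the product.}
By (\ref{ysmall}) and the inequality $1+z\le e^z$,
\begin{align*}
a_j&\le p\,(x_j+u/10)\le p\,e^{-(1-x_j)+u/10}&&\hbox{for }j=1,2,\\
a_3&\le(1-p)(y_3+2px_3)\le(1-p)\,e^{-(1-y_3)+2px_3},\\
a_j&\le e^{-p(1-x_j)-(1-p)(1-y_j)}&&\hbox{for }j\ge4.
\end{align*}
Multiplying these and using (\ref{xsmall}), we get
$$\prod_ja_j\le\beta\exp\left(-(1-p)u+\frac u5-pv+\frac{p(u+v)}2\right)\le\beta,$$
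a contradiction.
\end{proof}

{\bf Proof of Theorem~\ref{product}.} The lower bound comes from the example in the introduction. For the upper bound, suppose that $\A_1,\ldots,\A_k$ contain no proper multicolor sunflower, and take $\sigma=p/2$. Then $t_{p,\sigma}(\A_1,\ldots,\A_k)\le k(1-\sigma)^n$. Let $C$ be the constant of Theorem~\ref{sets} and put $\eps=(k(1-\sigma)^n)^{1/C}$, which is at most $1/2$ for large $n$. We can make the families sunflower-free by deleting total measure at most $\eps$. This lowers the product of their measures by at most $\eps$, so Lemma~\ref{exact} gives $\prod_j\mu_p(\A_j)\le p^2(1-p)+\eps$. \qed

\section{Concluding remarks}

$\bullet$ In the proof of Theorem~\ref{sets}, the hypothesis $p\le1/k^2$ is needed for Lemma~\ref{flex}. If one row of the array is nonconstant, then all the other rows must be zero, and this is impossible for $p=1/2$. We get around it in Theorem~\ref{count} by conditioning on most of the coordinates. That works because the sunflowers we start from are themselves distributed according to a product measure. In a fractional matching the petals may be placed adversarially, and conditioning on them can reveal too much about each set. This is the obstacle to Conjecture~\ref{conj}.

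$\bullet$ The deletions in Theorems~\ref{sets} and~\ref{vectors} destroy every multicolor sunflower, while the hypothesis can be checked by sampling. So $O(\eps^{-C})$ random sunflowers suffice to distinguish, with one-sided error, sunflower-free families from families that are $\eps$-far from sunflower-free. The number of samples is independent of $n$. We have made no attempt to optimize $C$, and we do not know how the best exponent grows with $k$.

$\bullet$ The conjecture of Mubayi and Wang for the uniform measure and general $k$ remains open. The proof of Lemma~\ref{exact} relies on the fact that, when $kp$ is small, giving an element to one petal makes up for the loss in all the other families, unless a second family is nearly a star. This fails for $p=1/2$.

$\bullet$ Lemma~\ref{cube} is useful only for families that are dense in a product space. Our arguments therefore give nothing new on the Erd\H{o}s--Rado conjecture, where the ground set may be arbitrarily large compared with the sets.

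\end{document}
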